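\documentclass[letterpaper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Po}{\mathcal P}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\Fav}{\operatorname{Fav}}

\title[Poincar\'e series and Buffon's needle]{Directional Poincar\'e series and \\ Buffon's needle for self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

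\begin{document}

\begin{abstract}
We study the projections of the $L^{-n}$-neighborhood of a planar self-similar set of dimension one, generated by $L$ similarities with a common linear part. We prove that their length is $n^{-1+o(1)}$ in almost every direction. For the four-corner Cantor set it lies between constant multiples of $1/n$ and $(\log n)/n$.

When the common rotation angle is Diophantine, we prove that the Favard length itself is $n^{-1+o(1)}$. This determines the exponent in Buffon's needle problem for these sets. The proof has parallels with the use of directional Poincar\'e series and local mixing in the work of Kim-Oh-Wang on higher rank flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The {\it Favard length} of a compact set $E\subset\C$ is the average length of its orthogonal projections:
$$\Fav(E)=\frac1{2\pi}\int_0^{2\pi}|\pi_\theta(E)|\,d\theta,\qquad \pi_\theta(z)=\operatorname{Re}(e^{-\ii\theta}z).$$
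Up to normalization, it is the probability that a long needle dropped at random near $E$ meets $E$.

The Favard length is positive if $E$ has Hausdorff dimension greater than one, and zero if the dimension is less than one. In the borderline dimension, a theorem of Besicovitch \cite{Bes} says that a purely unrectifiable set of finite length has Favard length zero. The Favard length of its $\delta$-neighborhood therefore tends to zero with $\delta$, but the theorem gives no rate. Finding the rate for self-similar sets is known as {\it Buffon's needle problem} for Cantor sets (\cite{PS}, \cite{Lab}). The aim of this paper is to find the exponent of decay in almost every direction, and to find the exponent of the average in the presence of a Diophantine rotation.

\subsection*{Background and motivation}
Fix an integer $L\ge2$, an angle $\alpha$ and points $z_1,\dots,z_L\in\C$. Consider the similarities
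$$S_b(z)=\lambda(z+z_b),\qquad \lambda=e^{\ii\alpha}/L,\qquad 1\le b\le L,$$
and their attractor $K=\bigcup_bS_b(K)$. We assume throughout that
\begin{itemize}
\item the {\it open set condition} holds: for some non-empty open set $V$, the sets $S_b(V)$ are disjoint subsets of $V$;
\item $K$ is not contained in a line.
\end{itemize}
Then $K$ has dimension one. We rescale so that $\operatorname{diam}K\le1$, and denote by $K_n$ the closed $L^{-n}$-neighborhood of $K$. The best known example is the four-corner Cantor set, for which $L=4$, $\alpha=0$ and the $z_b$ are the vertices of a square.

Mattila \cite{Mat} proved that $\Fav(K_n)\gg1/n$.\footnote{We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$. Constants may depend on the maps $S_b$, but not on directions or scales.} For the four-corner set, Bateman-Volberg \cite{BaV} improved this to $(\log n)/n$. For random Cantor sets, $1/n$ is the correct order, by Peres-Solomyak \cite{PS}; see also Chang-Shmerkin-Suomala \cite{CSS}.

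The known upper bounds for self-similar sets are much larger. For the four-corner set, Nazarov-Peres-Volberg \cite{NPV} obtained $n^{-1/6+\e}$, and the best bound known to us is $n^{-1/5+\e}$, due to Marshall \cite{Mar}. Power laws with small exponents hold for several other sets with $\alpha=0$ (\cite{LZ}, \cite{BLV}, \cite{LM}). For a general set with $\alpha=0$, Bond-Volberg \cite{BoV} obtained $e^{-c\sqrt{\log n}}$. For irrational rotations, we only know of bounds slower than every power of $n$ (\cite{Ero}, \cite{Dab}). We are not aware of a self-similar set for which the exponent was known, either on average or in almost every direction.

\subsection*{Directional Poincar\'e series}
Our approach has a parallel in a different borderline problem. Kim-Oh-Wang \cite{KOW}, building on Burger-Landesberg-Lee-Oh \cite{BLLO}, decide when a one-parameter diagonal flow attached to an Anosov group is recurrent. They proceed in three steps. They restrict the Poincar\'e series to a tube of bounded radius about the direction of the flow. They compute the growth of its truncations from a local mixing theorem. Finally, they turn divergence into almost sure recurrence by means of shadows and a second moment estimate. Since the criterion is the divergence of a series, and not an inequality between exponents, it also decides the critical case.

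There is an analogous series for $K$. Let $\mu$ be the self-similar measure on $K$ with equal weights, and let $\psi(x)=\max(1-|x|,0)$. The {\it truncated directional Poincar\'e series} of $K$ is
$$\Po_n(\theta)=L^n\iint\psi\big(L^n\pi_\theta(z-z')\big)\,d\mu(z)\,d\mu(z').$$
It is comparable to the sum of the weight $L^{-n}$ over all pairs of $n$-th generation pieces of $K$ whose displacement, magnified by $L^n$, lies in a tube of radius $2$ about the line $\ker\pi_\theta$ (Lemma \ref{basic}(4)). The Cauchy-Schwarz inequality gives $|\pi_\theta(K_n)|\ge1/\Po_n(\theta)$. We will show that this is close to an equality for most $\theta$.

\subsection*{Typical directions}
Our first theorem requires no hypothesis on $\alpha$.

\begin{theorem}[Exponent in typical directions]\label{main1}
For Lebesgue almost every $\theta$,
$$|\pi_\theta(K_n)|=n^{-1+o(1)}\quad\text{as }n\to\infty.$$
\end{theorem}

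In the absence of rotation, the upper and lower bounds differ only by a logarithm.

\begin{theorem}[Sets without rotation]\label{main2}
Suppose that $\alpha=0$. There exists $C>0$ such that for almost every $\theta$:
\begin{enumerate}
\item the limit $\sigma(\theta)=\lim_{n\to\infty}\Po_n(\theta)/n$ exists, and $0<\sigma(\theta)<\infty$;
\item for all sufficiently large $n$, depending on $\theta$,
$$\frac1{2\sigma(\theta)\,n}\le|\pi_\theta(K_n)|\le\frac{C\log n}{n}.$$
\end{enumerate}
\end{theorem}

\subsection*{The case of Diophantine rotations}
We call $\alpha$ {\it Diophantine} if there are $c,D>0$ such that $|\alpha/2\pi-p/q|\ge cq^{-D}$ for all $p\in\Z$ and $q\ge1$. Almost every angle is Diophantine. For such angles we can control the exceptional directions too, and Mattila's bound gives the true exponent.

\begin{theorem}[Buffon's needle exponent]\label{main3}
Suppose that $\alpha$ is Diophantine. For every $\e>0$ there exists $C_\e>0$ such that
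$$\frac1n\ll\Fav(K_n)\le\frac{C_\e}{n^{1-\e}}\quad\text{for all }n\ge1.$$
\end{theorem}

The proofs rest on the following picture. Choose a point of $K$ at random, and count the $j$-th generation pieces whose projections lie next to that of its own piece. We call these pieces the {\it stack} at time $j$. Tall stacks have a short total shadow. It therefore suffices to show that the stack reaches height about $n$ by time $n$ with a definite probability.

A second moment estimate as in \cite{KOW} would require a count of collinear triples of pieces, which we do not have. Instead we weight each member of the stack by its expected number of descendants in the stack a short time later. Local mixing (Proposition \ref{mixing}) shows that the total weight is almost a martingale plus a deterministic drift, and the drift is an increment of the Poincar\'e series. Optional stopping then does the work of the second moment, and it involves only pairs (Proposition \ref{stop}).

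\begin{remark}
\begin{enumerate}
\item We do not determine the exponent of the {\it average} $\Fav(K_n)$ when $\alpha$ is not Diophantine. In particular, we do not improve the bound of \cite{Mar} for the Favard length of the unrotated four-corner set. Our argument gives no sharp estimate for the measure of the directions in which $\sigma(\theta)$ is small.
\item Our argument resembles that of \cite{KOW} in outline, but uses none of its theorems. The covering of tall stacks (Lemma \ref{cover}) is from \cite{NPV}. The use of Salem's positivity argument together with a set of small values (Section \ref{sec.div}) follows \cite{NPV} and \cite{BoV}. Lemma \ref{EK} is the Erd\H os-Kahane argument (see \cite{PSS}), and combining Fourier decay with an $L^2$ bound is in the spirit of \cite{SS}. Lemma \ref{uniform} uses an argument of \cite{Fur} and \cite{NPS}. Following a random point is the analogue of the spine method for critical branching processes \cite{LPP}.
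\end{enumerate}
\end{remark}

\subsection*{Examples}
Take $L=4$ and $z_b=\pm1\pm\ii$, and denote the attractor by $K^\alpha$. For every $\alpha$, the disc of radius $\sqrt2/3$ about the origin verifies the open set condition. The set $K^0$ is a copy of the four-corner Cantor set.

\begin{corollary}
The median of $\theta\mapsto|\pi_\theta(K^0_n)|$ lies between constant multiples of $1/n$ and $(\log n)/n$ for $n\ge2$. For $\alpha=2\pi\sqrt2$, we have $\Fav(K^\alpha_n)=n^{-1+o(1)}$.
\end{corollary}

\section{Preliminaries}
In this section, we fix notation and collect elementary properties of the directional Poincar\'e series.

\medskip

We set
$$s_n(\theta)=|\pi_\theta(K_n)|\quad\text{and}\quad\theta_j=\theta-j\alpha,$$
so that $\pi_\theta(\lambda^jz)=L^{-j}\pi_{\theta_j}(z)$. The sequence $s_n(\theta)$ is non-increasing and at most $3$. We may therefore replace the maps $S_b$ by their $q$-fold compositions, which replaces $(L,\alpha)$ by $(L^q,q\alpha)$. Since $K$ is not contained in a line, we may thus assume that
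$$L\ge3\quad\text{and}\quad z_1,z_2,z_3\text{ are not collinear}.$$
When $\alpha=0$, this only requires a relabeling.

\subsection*{Words and offsets}
Let $\A=\{1,\dots,L\}$. For $u\in\A^a$, set $S_u=S_{u_1}\circ\dots\circ S_{u_a}$ and $p_u=S_u(0)$. Let $\D_a$ be the set of pairs $(u,v)\in\A^a\times\A^a$ with $u_1\ne v_1$. The {\it offset} of $u,v\in\A^a$ is
$$x^\theta(u,v)=L^a\pi_\theta(p_u-p_v).$$
For $u,v\in\A^a$ and $u',v'\in\A^j$, we have
\begin{equation}\label{cocycle}
x^\theta(uu',vv')=L^jx^\theta(u,v)+x^{\theta_a}(u',v').
\end{equation}
Note that $|p_u-p_v|\le\operatorname{diam}K\le1$.

Let $\omega,\omega'$ be independent sequences of independent uniform letters of $\A$. The points $X=\sum_{k\ge1}\lambda^kz_{\omega_k}$ and $X'=\sum_{k\ge1}\lambda^kz_{\omega'_k}$ have law $\mu$. If $\omega$ and $\omega'$ begin with $u,v\in\A^a$ respectively, then
\begin{equation}\label{near}
|X-X'-(p_u-p_v)|\le L^{-a}.
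\end{equation}

We use two standard consequences of the open set condition. First, by \cite{Hut},
\begin{equation}\label{frost}
\mu(B(z,t))\ll t\quad\text{for all $z\in\C$ and $t>0$.}
\end{equation}
Second, by \cite{Sch}, the open set $V$ can be chosen to meet $K$.

\begin{lemma}\label{sep}
There exists $\eta>0$ such that for all $a\ge1$ and $t\ge L^{-a}$,
$$L^{-2a}\sum_{\substack{(u,v)\in\D_a\\|p_u-p_v|\le t}}\frac1{\max(|p_u-p_v|,L^{-a})}\ll t^\eta.$$
\end{lemma}

\begin{proof}
Choose a word $w$ with $S_w(K)\subset V$, and let $d>0$ be the distance from $S_w(K)$ to $\C-V$. Suppose that $w$ occurs in $\omega_2\cdots\omega_k$. Then the open disc of radius $dL^{-k}$ about $X$ lies in $S_{\omega_1}(V)$. This set is disjoint from $S_b(\overline V)\supset S_b(K)$ for every $b\ne\omega_1$. The probability that $w$ does not occur there is $O(L^{-\eta k})$ for some $\eta>0$. Applying \eqref{frost} to $X'$, we get
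$$\Prob(\omega_1\ne\omega_1',\ |X-X'|\le t)\ll t^{1+\eta}\quad\text{for all }t>0.$$
By \eqref{near}, the number of $(u,v)\in\D_a$ with $|p_u-p_v|\le t$ is $O(L^{2a}t^{1+\eta})$ for $t\ge L^{-a}$. The lemma follows by summing over dyadic ranges of $|p_u-p_v|$.
\end{proof}

\subsection*{Fourier transforms}
Write $\langle\zeta,z\rangle=\operatorname{Re}(\bar\zeta z)$ and $\hat\mu(\zeta)=\E\,e^{-\ii\langle\zeta,X\rangle}$. Set
$$\phi(\zeta)=\frac1L\sum_{b\in\A}e^{-\ii\langle\zeta,z_b\rangle},\qquad\Phi_k(\zeta)=\prod_{j=1}^k\phi(\bar\lambda^j\zeta)=L^{-k}\sum_{u\in\A^k}e^{-\ii\langle\zeta,p_u\rangle}.$$
Then $\hat\mu(\zeta)=\Phi_k(\zeta)\hat\mu(\bar\lambda^k\zeta)$. Since $\operatorname{diam}K\le1$, we have $|\hat\mu(\zeta)|\ge1/2$ for $|\zeta|\le1$. We also have $\hat\psi(y)=\sin^2(y/2)/(y/2)^2$. As $L$ is an integer, $|\sin Lt|\le L|\sin t|$, and hence
\begin{equation}\label{mono}
0\le\hat\psi(Ly)\le\hat\psi(y).
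\end{equation}

\subsection*{Potentials}
For $l\in\Z$, define
$$g_l^\theta(x)=L^l\,\E\,\psi\big(L^l(x+\pi_\theta(X-X'))\big).$$
Thus $\Po_l(\theta)=g_l^\theta(0)$, and
\begin{equation}\label{ghat}
\widehat{g_l^\theta}(\xi)=|\hat\mu(\xi e^{\ii\theta})|^2\,\hat\psi(L^{-l}\xi).
\end{equation}

\begin{lemma}\label{basic}
Let $a,l\ge0$.
\begin{enumerate}
\item The function $g_l^\theta$ is supported in $[-2,2]$, and $0\le g_l^\theta\le\Po_l(\theta)\le L^l$. For each $x$, the map $\theta\mapsto g_l^\theta(x)$ is $L^{2l}$-Lipschitz.
\item The sequence $(\Po_j(\theta))_{j\in\Z}$ is non-decreasing.
\item $g_{a+l}^\theta(x)=L^{-a}\sum_{u,v\in\A^a}g_l^{\theta_a}\big(L^ax+x^\theta(u,v)\big)$.
\item $\Po_a(\theta)\asymp L^{-a}\#\{(u,v)\in\A^a\times\A^a:|x^\theta(u,v)|\le2\}$.
\item $\Po_{a+l}(\theta)\le C_0\Po_a(\theta)\Po_l(\theta_a)$ for a constant $C_0\ge1$.
\item $\int_0^{2\pi}\Po_l(\theta)\,d\theta\ll l+1$ and $s_l(\theta)\ge1/\Po_l(\theta)$.
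\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) follow from the definition, \eqref{mono} and \eqref{ghat}. Item (3) follows by conditioning on the first $a$ letters of $\omega$ and $\omega'$.

The upper bound for $\Po_a$ in (4) follows from (3) with $l=0$. For the lower bound, suppose that $\omega,\omega'$ begin with $u,v$ and that $|x^\theta(u,v)|\le2$. By \eqref{near}, $\psi(L^{a-2}\pi_\theta(X-X'))\ge2/3$. The right hand side of (4) is therefore $O(\Po_{a-2}(\theta))$, and we apply (2). Item (5) follows from (1), (3) and (4).

We have $\int_0^{2\pi}L^l\psi(L^l\pi_\theta z)\,d\theta\ll1/\max(|z|,L^{-l})$, so the first claim in (6) follows from \eqref{frost}. For the second, convolve $\pi_\theta\mu$ with $L^l1_{[0,L^{-l}]}$. The result is a probability density supported in $\pi_\theta(K_l)$, whose squared $L^2$-norm is $\Po_l(\theta)$. Now apply the Cauchy-Schwarz inequality.
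\end{proof}

For $m\ge1$, we denote by $\sigma_m$ the part of $\Po_m$ coming from distinct first letters:
$$\sigma_m(\theta)=L^m\,\E\big[\psi(L^m\pi_\theta(X-X'));\ \omega_1\ne\omega_1'\big]\ge0.$$
Conditioning on initial letters gives, for $a\ge1$ and $l\ge0$,
\begin{align}
\Po_m(\theta)&=\Po_{m-1}(\theta_1)+\sigma_m(\theta),\label{incr}\\
\sigma_{a+l}(\theta)&=L^{-a}\sum_{(u,v)\in\D_a}g_l^{\theta_a}\big(x^\theta(u,v)\big).\label{sigma}
\end{align}

\begin{lemma}\label{uniform}
If $\alpha/\pi$ is irrational, then $\sup_\theta\Po_m(\theta)\le L^{o(m)}$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Fix $h\ge1$. By Lemma \ref{basic}(5),
\begin{equation}\label{blocks}
\Po_{qh}(\theta)\le\prod_{i=0}^{q-1}C_0\Po_h(\theta_{ih})\quad\text{for all }q\ge1.
\end{equation}
The function $\log(C_0\Po_h)$ is continuous. By Jensen's inequality and Lemma \ref{basic}(6), its mean is at most $\log h+O(1)$. Its Birkhoff averages under the rotation by $h\alpha$ converge uniformly to this mean. Since $\Po_m$ is monotone in $m$,
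$$\limsup_{m\to\infty}\frac1m\log\sup_\theta\Po_m(\theta)\le\frac{\log h+O(1)}h.$$
Now let $h\to\infty$.
\end{proof}

\section{Local mixing for pairs of pieces}
In this section, we show that the potential $g_l^\theta$ hardly depends on $l$ at the offsets of pairs of words which separated long ago. We set
$$\Delta_l^\theta=g_{l+1}^\theta-g_l^\theta\quad\text{and}\quad R_{a,l}(\theta)=L^{-a}\sum_{(u,v)\in\D_a}\big|\Delta_l^{\theta_a}(x^\theta(u,v))\big|.$$
The goal is the following estimate. Its uniformity in $a$ is essential, because we will use it for $a$ exponentially large in $l$.

\begin{proposition}[Local mixing]\label{mixing}
There exist an integer $A\ge1$ and $c>0$ such that for all $l\ge1$ and $a\ge Al$,
$$\big|\{\theta\in[0,2\pi):R_{a,l}(\theta)>L^{-cl}\}\big|\ll L^{-cl}.$$
\end{proposition}

The next lemma is where we use that $z_1,z_2,z_3$ are not collinear.

\begin{lemma}\label{EK}
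There exists $\gamma>0$ such that for every $k\ge1$ and every disc $D$ of radius $L^k$, the set $\{\zeta\in D:|\Phi_k(\zeta)|>L^{-\gamma k}\}$ can be covered by $O(L^{k/2})$ unit discs.
\end{lemma}

\begin{proof}
Consider the lattice
$$\Lambda=\{\zeta\in\C:\langle\zeta,z_2-z_1\rangle,\langle\zeta,z_3-z_1\rangle\in2\pi\Z\}.$$
Choose $\delta>0$ so that $2(L+1)\delta$ is less than the minimal distance in $\Lambda$. There exists $\rho\in(0,1)$ such that $|\phi|\le\rho$ outside the $\delta$-neighborhood of $\Lambda$. For $\zeta\in D$ and $1\le j\le k$, let $n_j$ be a point of $\Lambda$ nearest to $\bar\lambda^j\zeta$. Call $j$ {\it far} if $|\bar\lambda^j\zeta-n_j|>\delta$. If $|\Phi_k(\zeta)|>\rho^{\e k}$, then fewer than $\e k$ indices are far.

There are $O(1)$ possibilities for $n_k$. Given $n_{j+1}$, the number of possibilities for $n_j$ is at most a constant $M$. If neither $j$ nor $j+1$ is far, there is only one, because then $|n_j-\bar\lambda^{-1}n_{j+1}|\le(L+1)\delta$. The number of possible values of $n_1$ is thus $O\big(M^{2\e k}\sum_{i\le\e k}\binom ki\big)$, which is $O(L^{k/2})$ for a small fixed $\e$. Since $n_1$ determines $\zeta$ up to a bounded error, the lemma holds with $L^{-\gamma}=\rho^\e$.
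\end{proof}

\begin{lemma}\label{flat}
With $\kappa=\min(2\gamma,1/2)$, we have for all $l\ge1$,
$$\int_0^{2\pi}\|\Delta_l^\theta\|_2^2\,d\theta\ll L^{-\kappa l}.$$
\end{lemma}

\begin{proof}
Fix a Schwartz function $\chi\ge0$ on $\C$ which is at least $1$ on the unit disc and has compactly supported Fourier transform. Expanding $|\Phi_k|^2$ and using \eqref{near} and \eqref{frost}, we get
$$\int|\Phi_k(\zeta)|^2\chi(L^{-k}\zeta)\,d\zeta\ll\#\{(u,v)\in\A^k\times\A^k:|p_u-p_v|\ll L^{-k}\}\ll L^k.$$
Since $|\hat\mu|\le|\Phi_k|\le1$, Lemma \ref{EK} gives
$$\int_{|\zeta|\le L^k}|\hat\mu(\zeta)|^4\,d\zeta\ll L^{k/2}+L^{(1-2\gamma)k}\ll L^{(1-\kappa)k}.$$
By \eqref{ghat}, the Fourier transform of $\Delta_l^\theta$ is $|\hat\mu(\xi e^{\ii\theta})|^2W(L^{-l}\xi)$, where
$$W(y)=\hat\psi(y/L)-\hat\psi(y)\ll\min(y^2,y^{-2}).$$
By Plancherel's theorem and polar coordinates, the integral in the lemma is
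$$\ll\int_\C|\hat\mu(\zeta)|^4\,W(L^{-l}|\zeta|)^2\,\frac{d\zeta}{|\zeta|}\ll L^{-4l}+\sum_{k\ge1}L^{-4|k-l|}L^{-\kappa k}\ll L^{-\kappa l}.\qedhere$$
\end{proof}

\subsection*{Proof of Proposition \ref{mixing}}
Choose $A\ge\max(6,4/\eta)$, with $\eta$ as in Lemma \ref{sep}. Let
$$G=\{\theta:\|\Delta_l^{\theta_a}\|_1\le L^{-\kappa l/4}\}.$$
Since $\Delta_l^\theta$ is supported in $[-2,2]$, Lemma \ref{flat} implies that the complement of $G$ has measure $O(L^{-\kappa l/2})$.

Fix $(u,v)\in\D_a$, and set
$$d=|p_u-p_v|\quad\text{and}\quad I(u,v)=\int_G\big|\Delta_l^{\theta_a}(x^\theta(u,v))\big|\,d\theta.$$
We have $x^\theta(u,v)=L^ad\cos(\theta-\beta)$ for some angle $\beta$. The integrand is $O(L^l)$, and it vanishes unless $|x^\theta(u,v)|\le2$. Hence
\begin{equation}\label{I1}
I(u,v)\ll\frac{L^l}{L^a\max(d,L^{-a})}.
\end{equation}

Now suppose that $d>L^{-a/2}$. The set $\{\theta:|x^\theta(u,v)|\le2\}$ then consists of two arcs of length $O(1/(L^ad))=O(L^{-a/2})$. On each of them, $|\partial_\theta x^\theta(u,v)|\ge L^ad/2$. Let $J$ be one of these arcs, and suppose that it contains a point $\theta^*\in G$. By Lemma \ref{basic}(1),
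$$\|\Delta_l^{\theta_a}-\Delta_l^{\theta^*_a}\|_\infty\ll L^{2l-a/2}\quad\text{for all }\theta\in J.$$
We replace $\Delta_l^{\theta_a}$ by $\Delta_l^{\theta_a^*}$ on $J$, and change variables from $\theta$ to $x^\theta(u,v)$. This gives
\begin{equation}\label{I2}
I(u,v)\ll\frac{L^{-\kappa l/4}+L^{2l-a/2}}{L^ad}.
\end{equation}

Use \eqref{I1} for $d\le L^{-a/2}$ and \eqref{I2} for $d>L^{-a/2}$. By Lemma \ref{sep} and the choice of $A$,
$$\int_GR_{a,l}(\theta)\,d\theta\ll L^{l-\eta a/2}+L^{-\kappa l/4}+L^{2l-a/2}\ll L^{-\kappa l/4}.$$
Markov's inequality finishes the proof, with $c=\kappa/8$.\qed

\medskip

From now on, $A$ and $c$ are these constants, and $c'=c/(A+1)$.

\begin{corollary}\label{conv}
The functions $\sigma_m$ converge almost everywhere to a finite function $\sigma\ge0$. Moreover, $|\sigma_m-\sigma|\ll L^{-c'm}$ outside a set of measure $O(L^{-c'm})$. If $\alpha/\pi$ is irrational, then $0<\int_0^{2\pi}\sigma\,d\theta<\infty$.
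\end{corollary}

\begin{proof}
Let $m\ge A+1$ and $l=\lfloor m/(A+1)\rfloor$. By \eqref{sigma}, $|\sigma_{m+1}-\sigma_m|\le R_{m-l,l}$. By Proposition \ref{mixing}, this is $O(L^{-c'm})$ outside a set of measure $O(L^{-c'm})$. Summing over $m$ proves the first two claims.

If $\alpha/\pi$ is irrational, then $\sigma_m\le\Po_m\le L^{o(m)}$ uniformly, by Lemma \ref{uniform}. Hence $\sum_m\|\sigma_{m+1}-\sigma_m\|_1<\infty$, and $\sigma_m\to\sigma$ in $L^1$. Finally, $\int_0^{2\pi}L^m\psi(L^m\pi_\theta z)\,d\theta\ge1$ whenever $|z|\le1$. Therefore $\int_0^{2\pi}\sigma_m\,d\theta\ge1-1/L$ for every $m$.
\end{proof}

\section{Divergence of the directional Poincar\'e series}\label{sec.div}
In this section, we bound the increments of $\Po_m(\theta)$ from below. We deduce that $\sigma$ is positive almost everywhere when $\alpha=0$. For Diophantine $\alpha$, we obtain a lower bound which holds in {\it every} direction.

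\begin{proposition}\label{salem}
There exist an integer $A_1\ge1$ and $c_1,C_1>0$ with the following property. For each $r\ge1$ there is a set $\N_r$ of angles, consisting of $O(L^{A_1r})$ arcs of total length $O(L^{-r})$, such that if
$$m\ge A_1r,\qquad\Po_m(\theta)\le c_1L^r\qquad\text{and}\qquad\theta_{m-A_1r}\notin\N_r,$$
then
$$\Po_{m+r+1}(\theta)-\Po_m(\theta)\ge L^{-C_1r^2}.$$
\end{proposition}

We first locate the small values of $\hat\mu$ on a line.

\begin{lemma}\label{ssv}
There exists $C>0$ such that for every angle $\beta$ and all $r,k\ge1$,
$$|\hat\mu(ye^{\ii\beta})|\ge L^{-Cr(r+k)}$$
for all $y\in[-L^r,L^r]$ outside a union of $O(L^r)$ intervals of length at most $L^{-k}$.
\end{lemma}

\begin{proof}
Fix an angle $\vartheta$, and let $f(t)=\phi(te^{\ii\vartheta})$. The vector $Q=(f,f',\dots,f^{(L-1)})$ satisfies $Q'=BQ$, where $B$ is the companion matrix of the polynomial $\prod_b(s+\ii\pi_\vartheta z_b)$. This matrix has bounded norm and purely imaginary spectrum. Triangularizing it by a unitary matrix and iterating Duhamel's formula gives $\|e^{tB}\|\ll(1+|t|)^{L-1}$. As $f(0)=1$, we get $|Q(t)|\gg L^{-r(L-1)}$ for $|t|\le L^r$.

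Since $|Q'|\ll|Q|$, there is a constant $t_0>0$ with the following property. On each interval $J\subset[-L^r,L^r]$ of length at most $t_0$, there are $F\in\{\operatorname{Re}f,\operatorname{Im}f\}$ and $0\le j\le L-1$ such that
$$|F^{(j)}|\gg L^{-r(L-1)}\quad\text{throughout }J.$$
Let $\delta=L^{-C'(r+k)}$ for a large constant $C'$. If $j=0$, then $|f|>\delta$ on $J$. If $j\ge1$, then $F$ has at most $j$ intervals of monotonicity in $J$, so $\{t\in J:|F(t)|\le\delta\}$ has at most $j$ components. The mean value theorem for $j$-th differences shows that each component has length $O((\delta L^{r(L-1)})^{1/j})$. This is at most $L^{-r-k}$ when $C'$ is large.

For $|y|\le L^r$, we have
$$|\hat\mu(ye^{\ii\beta})|\ge\frac12\prod_{i=1}^r\big|\phi(L^{-i}ye^{\ii(\beta-i\alpha)})\big|.$$
By the above, the $i$-th factor exceeds $\delta$ for $y$ outside $O(L^{r-i})$ intervals of length at most $L^{-k}$. Outside all of these intervals, $|\hat\mu(ye^{\ii\beta})|\ge\delta^r/2$.
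\end{proof}

\subsection*{Proof of Proposition \ref{salem}}
Choose $A_1\ge\max(6,1/\gamma)$, and set $k=A_1r$. Cover the annulus $L^k\le|\zeta|\le L^{k+r}$ by $O(L^{2r})$ discs of radius $L^k$, and apply Lemma \ref{EK}. We obtain a union $\N_r$ of $O(L^{2r+k/2})$ arcs of length $O(L^{-k})$ such that
\begin{equation}\label{offN}
|\Phi_k(L^kye^{\ii\vartheta})|\le L^{-r}\quad\text{for }\vartheta\notin\N_r\text{ and }1\le|y|\le L^r.
\end{equation}
Since $k\ge6r$, the set $\N_r$ has the required size.

Let $\theta$ and $m$ be as in the statement. Consider the measure
$$d\nu(y)=L^m|\Phi_m(L^mye^{\ii\theta})|^2\,dy=L^{-m}\sum_{u,v\in\A^m}e^{-\ii yx^\theta(u,v)}\,dy.$$
We integrate $\psi(L^{-r}y)$ against $\nu$ and keep only the terms with $u=v$. As $\hat\psi\ge0$, this gives
\begin{equation}\label{mass}
\nu([-L^r,L^r])\ge L^r.
\end{equation}

Next, for $0\le j\le m$ and any $\xi_0$, we have by Lemma \ref{basic}(2) and (4),
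\begin{align*}
\int_{|\xi-\xi_0|\le L^j}|\Phi_j(\xi e^{\ii\theta})|^2\,d\xi&\ll\int|\Phi_j(\xi e^{\ii\theta})|^2\,\hat\psi(L^{-j}(\xi-\xi_0))\,d\xi\\
&\ll L^{-j}\sum_{u,v\in\A^j}\psi(x^\theta(u,v))\ll\Po_m(\theta).
\end{align*}
Taking $j=m$ gives $\nu([-1,1])\ll\Po_m(\theta)$. Now take $j=m-k$, and use the factorization
$$\Phi_m(L^mye^{\ii\theta})=\Phi_{m-k}(L^mye^{\ii\theta})\,\Phi_k(L^kye^{\ii\theta_{m-k}}).$$
By \eqref{offN}, every interval $I\subset\{1\le|y|\le L^r\}$ of length at most $L^{-k}$ satisfies $\nu(I)\ll L^{-2r}\Po_m(\theta)$.

Apply Lemma \ref{ssv} with $\beta=\theta_m$. Let $T$ be the set obtained from $\{1\le|y|\le L^r\}$ by removing the exceptional intervals. By \eqref{mass} and the last two bounds,
$$\nu(T)\ge L^r-O(\Po_m(\theta))\ge L^r/2,$$
provided that $c_1$ is small. By \eqref{ghat},
$$\Po_{m+r+1}(\theta)-\Po_m(\theta)=\frac1{2\pi}\int|\hat\mu(ye^{\ii\theta_m})|^2\big(\hat\psi(L^{-r-1}y)-\hat\psi(y)\big)\,d\nu(y).$$
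The difference in parentheses is non-negative by \eqref{mono}. On $T$ it is at least $\hat\psi(1/3)-\hat\psi(1)>0$. The integral is therefore $\gg L^{-2Cr(r+k)}$, as desired.\qed

\begin{corollary}\label{positive}
If $\alpha=0$, then $\sigma(\theta)>0$ for almost every $\theta$.
\end{corollary}

\begin{proof}
By Lemma \ref{basic}(2) and (6), and the Borel-Cantelli lemma along powers of $2$, almost every $\theta$ satisfies
\begin{equation}\label{aeP}
\Po_m(\theta)\le m(\log m)^3\quad\text{for all large }m.
\end{equation}
(This holds for every $\alpha$.) For almost every $\theta$, we also have $\theta\notin\N_r$ for all large $r$, and $|\sigma_m(\theta)-\sigma(\theta)|\ll L^{-c'm}$ for all large $m$. For such $\theta$ and large $m$, apply Proposition \ref{salem} with $r=\lceil2\log_Lm\rceil$. By \eqref{incr},
$$(r+1)\big(\sigma(\theta)+O(L^{-c'm})\big)\ge\Po_{m+r+1}(\theta)-\Po_m(\theta)\ge L^{-C_1r^2}.$$
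Since $r^2=o(m)$, this forces $\sigma(\theta)>0$.
\end{proof}

\begin{corollary}\label{dioph}
Let $\alpha$ be Diophantine, $B>1$ and $\e>0$. Suppose that $n$ is sufficiently large, depending on $B$ and $\e$, and that $B^{-1}\log n\le m\le B\log n$. Then for every $\theta$ there exists $m'\in[m,2m]$ such that
$$\sum_{j=0}^{n-1}\sigma_{m'}(\theta_j)\ge n^{1-\e}.$$
\end{corollary}

\begin{proof}
Constants in this proof may depend on $B$. By the Erd\H os-Tur\'an inequality, there is $\delta>0$ such that $\theta_0,\dots,\theta_{n-1}$ has discrepancy $O(n^{-\delta})$, uniformly in $\theta$ \cite[Ch.~2]{KN}. Set $h=\lfloor\frac\delta2\log_Ln\rfloor$ and $q=\lceil m/h\rceil$. Note that $q=O(1)$. The function $\Po_h$ is $L^{2h}$-Lipschitz and has mean $O(h)$. Koksma's inequality \cite[Ch.~2]{KN} gives
$$\frac1n\sum_{j=0}^{n-1}\Po_h(\theta_j)\ll h+L^{2h}n^{-\delta}\ll h\quad\text{for every }\theta.$$
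We apply this at the starting angles $\theta_{ih}$, $0\le i<q$, and use Markov's inequality. For at least three quarters of the indices $j<n$, all $q$ numbers $\Po_h(\theta_{j+ih})$ are $O(h)$. For these indices, \eqref{blocks} gives
$$\Po_m(\theta_j)\le(\log n)^{O(1)}.$$

Choose $r\asymp\log\log n$ so that this bound is at most $c_1L^r$. The proportion of $j<n$ with $\theta_{j+m-A_1r}\in\N_r$ is $O(L^{-r}+L^{A_1r}n^{-\delta})$, which tends to zero. Proposition \ref{salem} thus applies to $\theta_j$ for at least half of the indices. Since $\Po_m$ is monotone in $m$, there exists $m'\in[m+1,m+r+1]$ with
$$\sum_{j=0}^{n-1}\big(\Po_{m'}(\theta_j)-\Po_{m'-1}(\theta_j)\big)\ge\frac{nL^{-C_1r^2}}{2(r+1)}=n^{1-o(1)}.$$
By \eqref{incr}, the sum $\sum_{j<n}\sigma_{m'}(\theta_j)$ equals the left hand side plus $\Po_{m'-1}(\theta_0)-\Po_{m'-1}(\theta_n)$. These two terms are at most $n^{o(1)}$, by Lemma \ref{uniform}.
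\end{proof}

\section{Stacks and Poincar\'e series}
In this section, we convert the growth of the directional Poincar\'e series into an upper bound for the projections. This is the main step in the proofs of all three theorems.

\medskip

Fix $\theta$. We write $\omega|j=\omega_1\cdots\omega_j$, and let $\F_j$ be the $\sigma$-algebra generated by $\omega|j$. The {\it height of the stack} at time $j$ is
$$Z_j=\#\{u\in\A^j:|x^\theta(u,\omega|j)|\le2\}.$$
We have $Z_0=1$. Offsets of single letters are at most $L$ in absolute value. Hence, by \eqref{cocycle}, a word in the stack at time $j+1$ extends a word in the stack at time $j$. In particular, $Z_{j+1}\le LZ_j$. For $H\ge1$, set
$$q_n(\theta,H)=\Prob\Big(\max_{0\le j\le n}Z_j<H\Big).$$

\begin{lemma}\label{cover}
For all $n,n'\ge0$ and $H\ge1$,
$$s_{n+n'}(\theta)\le\frac{10}H+q_n(\theta,H)\,s_{n'}(\theta_n).$$
\end{lemma}

\begin{proof}
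We have $K_{n+n'}=\bigcup_{w\in\A^n}S_w(K_{n'})$, and each piece has a projection of length $L^{-n}s_{n'}(\theta_n)$. The words $w$ along which the stack stays below $H$ account for the second term.

For any other $w$, choose $j\le n$ such that the stack of $w|j$ has height at least $H$. Let $J_w$ be the closed $2L^{-j}$-neighborhood of the convex hull of $\pi_\theta S_{w|j}(K)$. Then $|J_w|\le5L^{-j}$, and $J_w$ contains $\pi_\theta S_w(K_{n'})$. It also contains $\pi_\theta S_u(K)$ for every $u$ in the stack, since $S_u(K)$ is the translate of $S_{w|j}(K)$ by $p_u-p_{w|j}$. Hence
$$\pi_\theta\mu(J_w)\ge HL^{-j}\ge H|J_w|/5.$$
A finite family of intervals has a subfamily with the same union and multiplicity at most two. The union of the $J_w$ therefore has length at most $10/H$.
\end{proof}

\begin{proposition}\label{stop}
For all $m>l\ge1$, $n\ge1$ and $H\ge1$,
$$q_n(\theta,H)\sum_{j=0}^{n-1}\sigma_m(\theta_j)\le LH\max_{0\le j\le n}\Po_m(\theta_j)+\sum_{j=0}^{n-1}\ \sum_{m-l\le a\le j}R_{a,l}(\theta_{j-a}).$$
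\end{proposition}

\begin{proof}
For $u\in\A^j$ with $u\ne\omega|j$, define the {\it age} $a(u)\ge1$ to be $j$ minus the length of the longest common prefix of $u$ and $\omega$. Write $x_u=x^\theta(u,\omega|j)$ for $u\in\A^j$. We consider the process
$$Y_j=\sum_{\substack{u\in\A^j\\u\ne\omega|j}}g^{\theta_j}_{\max(l,\,m-a(u))}(x_u),\qquad Y_0=0.$$
By Lemma \ref{basic}(1) and (2),
\begin{equation}\label{YZ}
0\le Y_j\le\Po_m(\theta_j)Z_j.
\end{equation}

We compute $\E[Y_{j+1}\mid\F_j]$. For $u\in\A^j$ and $k\ge0$, \eqref{cocycle} and Lemma \ref{basic}(3) give
$$\E\Big[\sum_{b\in\A}g_k^{\theta_{j+1}}(x_{ub})\ \Big|\ \F_j\Big]=\frac1L\sum_{b,b'\in\A}g_k^{\theta_{j+1}}\big(Lx_u+x^{\theta_j}(b,b')\big)=g_{k+1}^{\theta_j}(x_u).$$
If $u\ne\omega|j$ has age $a$, then the words $ub$ have age $a+1$. There are three kinds of contributions.
\begin{itemize}
\item If $a<m-l$, the words $ub$ contribute $g_{m-a}^{\theta_j}(x_u)$. This is the term of $u$ in $Y_j$.
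\item If $a\ge m-l$, they contribute $g_{l+1}^{\theta_j}(x_u)$. This is the term of $u$ in $Y_j$ plus $\Delta_l^{\theta_j}(x_u)$.
\item The words $(\omega|j)b$ with $b\ne\omega_{j+1}$ have age one. By \eqref{sigma}, they contribute
$$\frac1L\sum_{b\ne b'}g_{m-1}^{\theta_{j+1}}\big(x^{\theta_j}(b,b')\big)=\sigma_m(\theta_j).$$
\end{itemize}
Therefore
\begin{equation}\label{drift}
\E[Y_{j+1}\mid\F_j]=Y_j+\sigma_m(\theta_j)+\mathcal E_j,\qquad\mathcal E_j=\sum_{\substack{u\in\A^j\\a(u)\ge m-l}}\Delta_l^{\theta_j}(x_u).
\end{equation}

If $u\in\A^j$ has age $a$, the last $a$ letters of $u$ and of $\omega|j$ form a pair $(u',v')\in\D_a$. By \eqref{cocycle}, $x_u=x^{\theta_{j-a}}(u',v')$. The word $v'$ is uniformly distributed in $\A^a$, so
\begin{equation}\label{err}
\E|\mathcal E_j|\le\sum_{m-l\le a\le j}R_{a,l}(\theta_{j-a}).
\end{equation}

Let $\tau$ be the minimum of $n$ and the first time $j$ at which $Z_j\ge H$. Then $Z_\tau\le LH$. By \eqref{drift}, optional stopping and \eqref{YZ},
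$$\E\sum_{j<\tau}\sigma_m(\theta_j)=\E Y_\tau-\E\sum_{j<\tau}\mathcal E_j\le LH\max_{0\le j\le n}\Po_m(\theta_j)+\sum_{j<n}\E|\mathcal E_j|.$$
We have $\sigma_m\ge0$, and $\tau=n$ with probability at least $q_n(\theta,H)$. The proposition now follows from \eqref{err}.
\end{proof}

For $n\ge2$, we set
$$l(n)=\lceil5c^{-1}\log_Ln\rceil\quad\text{and}\quad m(n)=(A+1)\,l(n).$$
Thus $m(n)\asymp\log n$ and $L^{-c'm(n)}=L^{-cl(n)}\le n^{-5}$.

\begin{corollary}\label{rec}
For each $n\ge2$, there is a set $\G_n$ of angles, whose complement has measure $O(n^{-3})$, with the following property. For all $\theta\in\G_n$, $m\ge m(n)$, $H\ge1$ and $n'\ge0$,
$$s_{n+n'}(\theta)\le\frac{10}H+\frac{LH\max_{0\le j\le n}\Po_m(\theta_j)+1}{\sum_{j=0}^{n-1}\sigma_m(\theta_j)}\;s_{n'}(\theta_n),$$
provided that the denominator is positive.
\end{corollary}

\begin{proof}
Let $l=l(n)$. Define $\G_n$ by the conditions
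$$R_{a,l}(\theta_j)\le n^{-2}\quad\text{for all }Al\le a\le n\text{ and }0\le j<n.$$
By Proposition \ref{mixing}, its complement has measure $O(n^2\cdot n^{-5})$. If $\theta\in\G_n$ and $m\ge m(n)$, then $m-l\ge Al$, so the double sum in Proposition \ref{stop} is at most $1$. It remains to apply Lemma \ref{cover}.
\end{proof}

\section{Decay of projections}
In this last section, we deduce the theorems of the introduction from Corollary \ref{rec}.

\subsection*{Proof of Theorem \ref{main2}}
Let $\alpha=0$. By Corollaries \ref{conv} and \ref{positive}, $\sigma_m(\theta)\to\sigma(\theta)\in(0,\infty)$ for almost every $\theta$. By \eqref{incr}, $\Po_m(\theta)/m\to\sigma(\theta)$. This proves (1), and the lower bound in (2) follows from Lemma \ref{basic}(6).

By the Borel-Cantelli lemma, we may also assume that $\theta\in\G_n$ for all large $n$. Apply Corollary \ref{rec} with $m=m(n)$, $H=n/(10Lm)$ and $n'=n$. The coefficient of $s_n(\theta)$ is
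$$\frac{n\Po_m(\theta)/(10m)+1}{n\,\sigma_m(\theta)},$$
which tends to $1/10$. Hence, for all large $n$,
$$s_{2n}(\theta)\le\frac{100L\,m(n)}n+\frac14s_n(\theta).$$
The numbers $t_k=2^ks_{2^k}(\theta)/k$ therefore satisfy $t_{k+1}\le C'+t_k/2$ for all large $k$, where $C'$ does not depend on $\theta$. Thus $\limsup_kt_k\le2C'$. Since $s_n(\theta)$ is non-increasing, the upper bound in (2) follows.\qed

\subsection*{Proof of Theorem \ref{main1}}
The lower bound follows from Lemma \ref{basic}(6) and \eqref{aeP}. If $\alpha/\pi$ is rational, the $q$-fold compositions of the $S_b$ have no rotation for a suitable $q$, and Theorem \ref{main2} gives the upper bound.

Suppose that $\alpha/\pi$ is irrational. Fix an integer $k\ge4$, and let $\e=1/k$ and $m=m(n)$. For almost every $\theta$, the following hold for all large $n$ and all $0\le i<k$.
\begin{enumerate}
\item $\theta_{in}\in\G_n$, by the Borel-Cantelli lemma.
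\item $|\sigma_m(\theta_j)-\sigma(\theta_j)|\ll n^{-5}$ for all $0\le j<kn$, by Corollary \ref{conv} and the Borel-Cantelli lemma.
\item $\sum_{in\le j<(i+1)n}\sigma(\theta_j)\gg n$, by Corollary \ref{conv} and Birkhoff's theorem.
\end{enumerate}
By Lemma \ref{uniform}, we also have $\sup\Po_m\le n^\e$ for large $n$. Take $H=n^{1-3\e}$. At each starting angle $\theta_{in}$, the coefficient in Corollary \ref{rec} is then at most $n^{-\e}$ for large $n$. Applying the corollary $k$ times gives
$$s_{kn}(\theta)\le\frac{10k}{n^{1-3\e}}+3n^{-k\e}=\frac{10k}{n^{1-3\e}}+\frac3n.$$
Since $s_n(\theta)$ is non-increasing and $k$ is arbitrary, the theorem follows.\qed

\subsection*{Proof of Theorem \ref{main3}}
The lower bound is Mattila's. It follows from Lemma \ref{basic}(6) and Jensen's inequality.

For the upper bound, fix $0<\e<1/3$ and let $n$ be large. For each $\theta$, Corollary \ref{dioph} provides $m'\in[m(n),2m(n)]$ with $\sum_{j<n}\sigma_{m'}(\theta_j)\ge n^{1-\e}$. By Lemma \ref{uniform}, $\sup\Po_{2m(n)}\le n^\e$. Apply Corollary \ref{rec} with this $m'$, with $H=n^{1-3\e}$ and with $n'=n$. For all large $n$, we get
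$$s_{2n}(\theta)\le\frac{10}{n^{1-3\e}}+\frac14s_n(\theta_n)\quad\text{for every }\theta\in\G_n.$$
The complement of $\G_n$ has measure $O(n^{-3})$, and $s_{2n}\le3$. Integrating over $\theta$, we obtain
$$\Fav(K_{2n})\le\frac{11}{n^{1-3\e}}+\frac14\Fav(K_n)\quad\text{for all large }n.$$
The numbers $t_k=2^{k(1-3\e)}\Fav(K_{2^k})$ thus satisfy $t_{k+1}\le22+t_k/2$ for all large $k$, so they are bounded. Since $\Fav(K_n)$ is non-increasing and $\e$ is arbitrary, this finishes the proof.\qed

\end{document}
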